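\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Ok}{\mathcal{O}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}[1]{\langle #1\rangle}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Near}{Near}
\DeclareMathOperator{\Link}{Link}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title{Undecidability of Galois embedding problems for function fields over $p$-adic fields and number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
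Let $F$ be a function field in one variable over a subfield of a $p$-adic field, for instance $\Q(t)$ or $\Q_p(t)$.
We use a differential symbol attached to the Gauss valuation to encode polynomial equations over a global field of characteristic $p$ by conditions on central simple algebras over $F$.
From this we deduce that no algorithm decides whether a finite Galois embedding problem over $F$ is solvable.
Over $\Q(t)$ this holds already for $2$-groups.
It follows that Hilbert's Tenth Problem over $F$ has a negative answer even for homogeneous spaces of $\SL_n$.
\end{abstract}

\section{Introduction}

Kim and Roush \cite{KR} showed that diophantine equations over $K(t)$ are undecidable when $K$ is a subfield of a $p$-adic field with $p$ odd.
Degroote and Demeyer \cite{DD} obtained this for all $p$-adic fields, the dyadic ones included.
Other function fields are covered by Moret-Bailly \cite{MB}, Eisentr\"ager \cite{Eis}, and Becher, Daans and Dittmann \cite{BDD}.
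These proofs rest on Denef's use of an elliptic curve of rank one \cite{Denef}.
They give no information on the varieties for which one might still hope for an algorithm, such as homogeneous spaces of linear algebraic groups, which satisfy local-global principles over $p$-adic function fields in many cases \cite{CTPS}.
We show that undecidability is present there too, and that it can be read off from the absolute Galois group alone.

\begin{theorem}\label{main}
Let $K_0$ be a subfield of a $p$-adic field and let $F$ be a function field in one variable over $K_0$.
There is a finite Galois extension $P/F$ for which no algorithm solves the following problem.
\begin{quote}
Given a finite group $G$ and a surjective homomorphism $f\colon G\to\Gal(P/F)$, decide whether there are a Galois extension $L/F$ containing $P$ and an isomorphism $\Gal(L/F)\cong G$ which turns restriction to $P$ into $f$.
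\end{quote}
For $F=\Q(t)$ one can choose $P$ such that the problem is undecidable for $2$-groups $G$.
\end{theorem}

The input of this problem is purely group-theoretic.
The theorem applies to every finitely generated field of characteristic zero which is not a number field, because finitely generated fields of characteristic zero embed in $p$-adic fields.

\begin{cor}\label{h10}
Let $F$ be as above. There is an element $t\in F$, transcendental over $K_0$, such that no algorithm decides whether a given homogeneous space of some $\SL_n$ over $\Q(t)$, with finite geometric stabilizer, has an $F$-point.
If $F$ is a rational function field over $K_0$, then $t$ can be any generator.
\end{cor}

Hilbert's Tenth Problem asks for an algorithm to decide the solvability of polynomial equations.
Matiyasevich, completing work of Davis, Putnam and Robinson, showed that there is none over $\Z$, and a negative answer over $\Q$ has recently been announced \cite{OpenAI,BB}.
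Embedding problems are very special diophantine problems, and they are well behaved in the situations closest to ours.
If $K$ is a $p$-adic field, every split embedding problem over $K(t)$ is solvable \cite{Pop}.
Over a number field, the Brauer--Manin obstruction is the only obstruction to rational points on the homogeneous spaces that come from embedding problems for nilpotent groups \cite{HW}.
Undecidability is known for the first-order theory of specially constructed classes of absolute Galois groups \cite{CDM}, but we know of no earlier result of this kind for embedding problems over a field such as $\Q(t)$ or $\Q_p(t)$.
Our method says nothing about embedding problems over number fields, or about Hilbert's Tenth Problem over $\C(t)$.

The source of undecidability in this paper is not an elliptic curve but the following theorem.

\begin{theorem}[Pheidas \cite{Pheidas} for $p$ odd, Videla \cite{Videla} for $p=2$]\label{pv}
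Let $q$ be a power of $p$. No algorithm decides whether a finite system of polynomial equations with coefficients in $\F_p[t]$ has a solution in $\F_q(t)$.
\end{theorem}

The field $\F_q(t)$ is the residue field of the Gauss valuation on a $p$-adic rational function field.
Modulo $p$-th powers, the units congruent to $1$ still contain copies of its additive group.
Our task is to recover its multiplication from symbol algebras, using only conditions that can be satisfied exactly over a number field.

Section~\ref{sec-def} collects facts on central simple algebras and turns systems of conditions on them into embedding problems.
In Section~\ref{sec-symbol} we define a differential symbol for the Gauss valuation.
It is a truncation of the logarithmic symbol underlying the computations of Bloch and Kato \cite{BK}, but we need only its definition.
In Section~\ref{sec-norms} we show that a certain class of rational functions consists of reduced norms.
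The criterion, that all local factors have degree divisible by $p$, is modelled on Pourchet's work on sums of squares \cite{Pourchet}, and plays the role of the even degree condition of \cite{DD}.
Section~\ref{sec-undec} contains the encoding and the proofs of the results above.
The identity used there for multiplication is a form of the five-term relation, familiar from the work of Dennis and Stein \cite{DS}.

\section{Definitions}\label{sec-def}

All fields in this section have characteristic zero.
We write $\mathcal G_F$ for the absolute Galois group of $F$, and homomorphisms on it are continuous.

\begin{defi}
A \emph{lifting problem} over $F$ is a pair $(\rho,f)$, where $\rho\colon\mathcal G_F\to\Gamma$ is a homomorphism to a finite group and $f\colon G\to\Gamma$ is a surjection from a finite group.
It is \emph{solvable} over an extension $F'$ of $F$ if the restriction of $\rho$ to $\mathcal G_{F'}$ lifts to a homomorphism $\mathcal G_{F'}\to G$.
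\end{defi}

In the embedding problems of Theorem~\ref{main}, both $\rho$ and its lift are surjective.
A lifting problem is solvable over $F$ if and only if, for some subgroup $G'\subseteq G$ with $f(G')=\rho(\mathcal G_F)$, the embedding problem $G'\to\rho(\mathcal G_F)$ is solvable.
Therefore it suffices to prove that lifting problems are undecidable.

Conjugacy classes of homomorphisms $\mathcal G_F\to G$ correspond to $G$-torsors over $F$.
So $(\rho,f)$ is solvable exactly when the $\Gamma$-torsor of $\rho$ is induced from a $G$-torsor.
The wreath product $G\wr S_d=G^d\rtimes S_d$ is the automorphism group of the trivial $G$-torsor over a set of $d$ points.
By descent, a $(G\wr S_d)$-torsor over $F$ is the same as an \'etale $F$-algebra $L$ of degree $d$ together with a $G$-torsor over $L$.
This correspondence is functorial in $G$ and $F$.

\begin{lemma}\label{scalars}
Let $F_1/F_0$ be an extension of degree $d$ and let $(\rho,f)$ be a lifting problem over $F_1$.
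Let $\rho'\colon\mathcal G_{F_0}\to\Gamma\wr S_d$ correspond to the pair $(F_1,\rho)$, and let $f'\colon G\wr S_d\to\Gamma\wr S_d$ be induced by $f$.
Then $(\rho',f')$ is solvable over an extension $F$ of $F_0$ if and only if $(\rho,f)$ is solvable over every factor of $F_1\otimes_{F_0}F$.
\end{lemma}

\begin{proof}
Both statements say that the $\Gamma$-torsor of $\rho$ over $F_1\otimes_{F_0}F$ is induced from a $G$-torsor.
\end{proof}

Let $p$ be a prime and $C=\Z/p\Z$, and suppose that $F$ contains a fixed primitive $p$-th root of unity $\zeta$.
Kummer theory identifies $F^*/F^{*p}$ with the group of homomorphisms $\mathcal G_F\to C$, and we write $\chi_x$ for the character of $x$.
We denote by $(x,y)$ the Brauer class of the symbol algebra of degree $p$.
It is bimultiplicative and satisfies the Steinberg relation $(x,1-x)=0$.
Let $U$ be the group of unipotent upper triangular $3\times3$ matrices over $\F_p$.
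It is the central extension of $C^2$ by $C$ whose class is the cup product of the two projections.

\begin{theorem}[{\cite[\S4.7]{GS}, \cite[Theorem 15.12]{Milnor}}]\label{symbols}
For $x,y\in F^*$ the following are equivalent:
\begin{enumerate}
\item $(x,y)=0$;
\item $\chi_x\cup\chi_y=0$, that is, $(\chi_x,\chi_y)\colon\mathcal G_F\to C^2$ lifts to $U$;
\item the element $\{x,y\}$ is divisible by $p$ in Milnor's group $K_2(F)$.
\end{enumerate}
\end{theorem}

For a central simple algebra $\Delta$ over a subfield of $F$, we write $\Nrd(\Delta_F)\subseteq F^*$ for the group of nonzero reduced norms of $\Delta$ over $F$.

\begin{theorem}[{\cite[\S2.6]{GS}}]\label{normprinciple}
If a finite extension $L/F$ splits $\Delta$, then $N_{L/F}(L^*)\subseteq\Nrd(\Delta_F)$.
\end{theorem}

\begin{theorem}[{\cite[\S32 and Theorem 33.15]{Reiner}}]\label{global}
Let $E$ be a totally imaginary number field containing $\zeta$, and let $\mathfrak p_1\ne\mathfrak p_2$ be finite places of $E$.
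There is a symbol algebra $\Delta$ of degree $p$ over $E$ which is non-split exactly at $\mathfrak p_1$ and $\mathfrak p_2$.
A finite extension of $E$ splits $\Delta$ if and only if all its local degrees above $\mathfrak p_1$ and $\mathfrak p_2$ are divisible by $p$.
Moreover $\Nrd(\Delta_E)=E^*$.
\end{theorem}

\begin{defi}
Fix a field $F_1\ni\zeta$ and \emph{parameters} $a_1,\dots,a_r\in F_1^*$, and let $\Delta$ be the symbol algebra of $a_1$ and $a_2$.
A \emph{symbol system} in unknowns $z_1,\dots,z_n$ is a finite list of conditions of the two forms
\[
(M,M')=0\qquad\text{and}\qquad M\in\Nrd(\Delta_F),
\]
where $M$ and $M'$ are Laurent monomials in the unknowns and the parameters.
A \emph{solution} in a field $F\supseteq F_1$ is a point of $(F^*)^n$ at which these conditions hold over $F$.
\end{defi}

For $p=2$ the conditions say that certain $2$-fold and $3$-fold Pfister forms are hyperbolic.

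\begin{prop}\label{translate}
Let $\rho=(\chi_{a_1},\dots,\chi_{a_r})\colon\mathcal G_{F_1}\to C^r$.
From a symbol system one can compute a surjection of finite groups $f\colon G\to C^r$ such that, for every field $F\supseteq F_1$, the system has a solution in $F$ if and only if $(\rho,f)$ is solvable over $F$.
If $p=2$, then $G$ is a $2$-group.
\end{prop}

\begin{proof}
Let $T\subseteq(C\times U)\wr S_p$ consist of the elements $((c_i,u_i)_{i},\sigma)$ for which all $u_i$ have the same image $\bar u$ in $C^2$.
Sending such an element to $(\sum c_i,\bar u)$ gives a surjective homomorphism $T\to C^3$.
We claim that, for $y\in F^*$,
\begin{equation}\label{Tgroup}
y\in\Nrd(\Delta_F)\iff(\chi_y,\chi_{a_1},\chi_{a_2})\text{ lifts to }T.
\end{equation}

The group $T$ is the full preimage of the diagonal subgroup $C^2\times S_p$ of $C^2\wr S_p$.
So a homomorphism $\mathcal G_F\to T$ above $(\chi_{a_1},\chi_{a_2})$ amounts to an \'etale algebra $L$ of degree $p$, a class $\lambda\in L^*/L^{*p}$, and a lift of $(\chi_{a_1},\chi_{a_2})$ to $U$ over $L$.
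By Theorem~\ref{symbols}, such a lift exists exactly when $L$ splits $\Delta$.
The component $\sum c_i$ is the corestriction of $\chi_\lambda$, which is the character of $N_{L/F}(\lambda)$.
Since $F^{*p}\subseteq N_{L/F}(L^*)$, the right side of \eqref{Tgroup} says that $y$ is a norm from an \'etale algebra of degree $p$ which splits $\Delta$.
This implies the left side by Theorem~\ref{normprinciple}.
Conversely, let $y=\Nrd(g)$.
If $\Delta_F$ is split, take $L=F\times\dots\times F$.
If not, $\Delta_F$ is a division algebra and we take a maximal subfield containing $g$.
This proves the claim.

Now put $V=C^r\times C^n$.
Every monomial defines a linear form on $V$.
A condition of the first form thus gives a map $V\to C^2$, along which we pull back $U\to C^2$.
A condition of the second form gives a map $V\to C^3$, along which we pull back $T\to C^3$.
Let $G$ be the fibre product of these pullbacks over $V$, and let $f$ be its projection to $C^r$.
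A lift of $\rho$ to $G$ consists of characters $\chi_{z_1},\dots,\chi_{z_n}$ together with one lift to $U$ or $T$ for each condition.
Theorem~\ref{symbols} and \eqref{Tgroup} finish the proof.
For $p=2$, both $U$ and $T$ are $2$-groups.
\end{proof}

\section{A differential symbol for the Gauss valuation}\label{sec-symbol}

From here on, $K$ is a $p$-adic field which contains $\zeta$ and has ramification index at least $p+2$ over $\Q_p$.
Every $p$-adic field lies in such a field.
Let $\Ok_K$ be its valuation ring, $\pi$ a uniformizer and $\F_q$ the residue field, and put
\[
m=p+1.
\]
Let $\Omega$ be the completion of $K(t)$ for the Gauss valuation, and let $\Ok$ be its valuation ring.
It has uniformizer $\pi$ and residue field $k=\F_q(t)$.
We write $\bar x$ for the residue of $x\in\Ok$.

The ring $\Ok_K/\pi^{m+1}$ has characteristic $p$, so it equals $\F_q[\eps]/(\eps^{m+1})$, where $\eps$ is the class of $\pi$.
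Adjoining $t$ and localizing, we get
\[
A:=\Ok/\pi^{m+1}\Ok=k[\eps]/(\eps^{m+1}).
\]
We write $\tilde x$ for the class in $A$ of $x\in\Ok$.
The ring $A$ carries the commuting derivations $\partial_1=\eps\,\partial/\partial\eps$ and $\partial_2=t\,\partial/\partial t$.

\begin{defi}
For $x=\pi^iu\in\Omega^*$ with $u\in\Ok^*$, put
\[
D_1x=i+\frac{\partial_1\tilde u}{\tilde u},\qquad D_2x=\frac{\partial_2\tilde u}{\tilde u},\qquad Dx=(D_1x,D_2x)\in A^2 .
\]
For $x,y\in\Omega^*$ we define the \emph{differential symbol}
\[
J(x,y)=D_1x\cdot D_2y-D_2x\cdot D_1y\in A .
\]
\end{defi}

The map $D$ is a homomorphism which vanishes on $p$-th powers and on $-1$.
We have $D\pi=(1,0)$ and $Dt=(0,1)$.

\begin{prop}\label{Jzero}
If $(x,y)=0$ over $\Omega$, then $J(x,y)=0$.
\end{prop}

\begin{proof}
The symbol $J$ is bimultiplicative and alternating, and $pA=0$.
By Theorem~\ref{symbols} it suffices to show that $J$ factors through $K_2(\Omega)$, which means $J(x,1-x)=0$ for $x\neq0,1$.

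For nonzero $x\in\Ok$, the definition gives $\partial_j\tilde x=\tilde x\,D_jx$ for $j=1,2$.
If moreover $1-x$ is a unit, then
\[
D(1-x)=-\frac{\tilde x}{1-\tilde x}\,Dx,
\]
so $J(x,1-x)=0$.
If $x\in\Ok$ and $1-x$ is not a unit, then $x$ is a unit and we exchange the roles of $x$ and $1-x$.
If $x\notin\Ok$, then $1-x=-x(1-x^{-1})$ gives $J(x,1-x)=-J(x^{-1},1-x^{-1})=0$.
\end{proof}

In particular, $(z,\pi)=0$ implies $D_2z=0$.
The next lemma singles out the elements which will stand for elements of $k$.

\begin{lemma}\label{level}
Let $z\in\Omega^*$ satisfy $D_2z=0$ and $D_1z\in\eps^pA$.
Then $D_1z=b^p\eps^m$ for a unique $b\in k$.
\end{lemma}

\begin{proof}
The constant term of $D_1z$ is the valuation of $z$ modulo $p$.
It is zero, so after multiplication by a $p$-th power we may assume that $z$ is a unit.
In $\partial_1\tilde z=\tilde z\,D_1z$, the coefficient of $\eps^p$ on the left vanishes.
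Hence so does the coefficient of $\eps^p$ in $D_1z$, and $D_1z=a\eps^m$ with $a\in k$.
Since the derivations commute, $\partial_2D_1z=\partial_1D_2z=0$.
Thus $da/dt=0$, and $a$ is a $p$-th power in $k$.
\end{proof}

The vanishing of $J(x,y)$ is only useful when we know that $Dx$ or $Dy$ is not degenerate.
This information will come from reduced norms.

\begin{lemma}\label{localnorm}
Let $\Delta$ be a central division algebra of degree $p$ over $K$.
Let $o\in\Ok^*$ be such that $\bar o$ has a simple zero at $t=0$.
If $c\in o\cdot\Nrd(\Delta_\Omega)$, then $D_2c$ is a unit of $A$.
\end{lemma}

\begin{proof}
Let $K'/K$ be the unramified extension of degree $p$.
Then $\Delta=\bigoplus_{i=0}^{p-1}K'\Pi^i$, where $\Pi^p=\pi$ and conjugation by $\Pi$ generates $\Gal(K'/K)$.
The field $\Omega'=K'\otimes_K\Omega$ is unramified over $\Omega$, with residue field $\F_{q^p}(t)$.

Write $c=o\Nrd(g)$.
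As $\Nrd(\Pi)=\pm\pi$, multiplying $g$ by a power of $\Pi$ does not change $D_2c$.
So we may assume $g=\sum g_i\Pi^i$, where the $g_i\in\Omega'$ are integral and $g_0$ is a unit.
The matrix of $g$ over $\Omega'$ is then triangular modulo $\pi$, with the conjugates of $g_0$ on the diagonal.
Hence $\Nrd(g)$ is a unit whose residue is a norm from $\F_{q^p}(t)$.
The place $t=0$ is inert in this extension, so the order of $\bar c$ at $t=0$ is $1$ modulo $p$.
The constant term of $D_2c$ is $t\bar c\,'/\bar c$.
It takes the value $1$ at $t=0$, and is therefore nonzero.
\end{proof}

\section{A class of reduced norms}\label{sec-norms}

Choose a number field $E_0\subseteq K$ which is dense in $K$ and contains $\zeta$.
We may assume $\pi\in E_0$.
The ring $\oo=E_0\cap\Ok_K$ is local, with maximal ideal $\pi\oo$ and residue field $\F_q$.
Choose a negative integer $d$ which is a square in $\Q_p$ but not in $E_0$, and put $E=E_0(\sqrt d)\subseteq K$.
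Then $E$ is totally imaginary, and its two $E_0$-embeddings into $K$ define two different places.
Let $\Delta$ be the algebra given by Theorem~\ref{global} for these places.
In particular $\Delta_K$ is a division algebra.

\begin{defi}
A monic polynomial $B\in\oo[t]$ is \emph{admissible} if every irreducible factor of $\bar B\in\F_q[t]$ has degree divisible by $p$.
Let $R\subseteq E_0(t)$ be the ring of all fractions $N/B$ with $B$ admissible, $N\in\oo[t]$ and $\deg N\le\deg B$.
\end{defi}

We have $R\subseteq\Ok$, and the kernel of the reduction map $R\to k$ is $\pi R$.
Its image $H$ is the ring of functions in $k$ which are regular at every place of degree prime to $p$, including the infinite place.
This is a Dedekind domain with fraction field $k$, whose maximal ideals correspond to those places.

\begin{prop}\label{norms}
Every element of $1+\pi R$ is a unit of $R$ and lies in $\Nrd(\Delta_{E(t)})$.
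\end{prop}

\begin{proof}
Such an element has the form $(B+\pi N)/B=aB'/B$, where $a\in\oo^*$ and $B'$ is monic with the same reduction as $B$.
So $B'$ is admissible and the element is a unit of $R$.
Constants are reduced norms by Theorem~\ref{global}.
It remains to show that an admissible polynomial $B$ is a reduced norm.

Let $g$ be a monic irreducible factor of $B$ over $E$, and let $E'=E(\theta)$ with $g(\theta)=0$.
The local degrees of $E'/E$ above the two chosen places are degrees of monic irreducible factors of $B$ over $K$.
The reduction of such a factor divides $\bar B$, so its degree is divisible by $p$.
By Theorem~\ref{global}, $E'$ splits $\Delta$.
Therefore $g=N_{E'(t)/E(t)}(t-\theta)$ is a reduced norm by Theorem~\ref{normprinciple}.
\end{proof}

To use this proposition we need a version of Theorem~\ref{pv} in which solutions can be found in $H$.
Fix a monic $B_0\in\oo[t]$ of degree $p$ with irreducible reduction, and put
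\[
h=\frac1{B_0}\in R,\qquad o=\frac t{B_0}\in R .
\]
Note that $o$ satisfies the hypothesis of Lemma~\ref{localnorm}.

\begin{defi}
A \emph{basic system} in unknowns $X_1,\dots,X_n$ consists of the equations $X_1=1$, $X_2=\bar h$, $X_3=\bar o$ and finitely many equations of the forms $X_i+X_j=X_l$ and $X_iX_j=X_l$.
\end{defi}

The way of expressing ``$\neq0$'' in the next proof is a standard device; compare \cite{MB2}.

\begin{prop}\label{basic}
From a system $S$ of polynomial equations over $\F_p[t]$ one can compute a basic system $S'$ with the following properties.
If $S$ has a solution in $k$, then $S'$ has a solution in $H$.
If $S'$ has a solution in $k$, then so has $S$.
\end{prop}

\begin{proof}
Consider the polynomial
\[
\varphi(W)=\prod_{(a,b)\in\F_p^2\setminus\{0\}}\bigl(W^p-W-a\bar h-b\bar o\bigr).
\]
Each function $a\bar h+b\bar o$ in this product has a simple pole at $\bar B_0$.
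The pole orders of $w^p-w$ are divisible by $p$ for every $w\in k$, so $\varphi$ has no root in $k$.

Let $\mathfrak m$ be a maximal ideal of $H$.
The linear form $(a,b)\mapsto\operatorname{Tr}_{(H/\mathfrak m)/\F_p}(a\bar h+b\bar o)$ on $\F_p^2$ has a nonzero kernel.
Hence one of the factors of $\varphi$ has a simple root modulo $\mathfrak m$.
By Hensel's Lemma, it has a root modulo every power of $\mathfrak m$.
The Chinese Remainder Theorem now shows that, for every nonzero $Y_0\in H$, the equation
\begin{equation}\label{nonzero}
Y_0Z=\varphi(W)
\end{equation}
has a solution $Z,W\in H$.
For $Y_0=0$ it has no solution in $k$.

In each equation of $S$, replace $t$ by $\bar o/\bar h$ and each unknown $Y_i$ by $Y_i/Y_0$, and clear the denominators.
Then add equation \eqref{nonzero}.
Since $H$ has fraction field $k$, the resulting system has the two required properties.
Its coefficients are polynomials in $\bar h$ and $\bar o$ over $\F_p$.
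We bring it into basic form by introducing a new unknown for every intermediate sum and product.
\end{proof}

\section{Undecidability}\label{sec-undec}

We now translate basic systems into symbol systems over $E(t)$.
For $x\in R$ put
\[
u(x)=1-\pi^m(ox)^p,\qquad u'(x)=1-\pi^m\,t\,(ox)^p .
\]
The parameters are two elements of $E^*$ which define $\Delta$, together with
\[
\pi,\quad t,\quad 1-t,\quad o,\quad 1-\pi^po,\quad 1-\pi^{m+1}o,\quad u(1),\quad u(h),\quad u(o).
\]
They do not depend on the system to be translated.

\begin{defi}
For $j\in\{p,m+1\}$, let $\Near_j(z)$ stand for the conditions
\[
(z,\pi)=0,\qquad\bigl(z(1-\pi^jo),\,c\bigr)=0,\qquad c/o\in\Nrd(\Delta_F),
\]
where $c$ is a new unknown at each occurrence.
Let $\Link(z,z',y)$ stand for the conditions
\[
(z',\pi t)=0,\qquad(y,t)=0,\qquad\bigl(z/z',\,\pi y/z'\bigr)=0 .
\]
\end{defi}

We first show that these conditions can be satisfied in $E(t)$, and then determine what they imply in $\Omega$.

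\begin{lemma}\label{exact}
Let $x_1,x_2,x_3\in R$. The following can be satisfied in $E(t)$:
\begin{enumerate}
\item $\Near_p\bigl(u(x_1)\bigr)$;
\item $\Near_{m+1}\bigl(u(x_1)u(x_2)/u(x_3)\bigr)$, provided that $\bar x_1+\bar x_2=\bar x_3$;
\item $\Link\bigl(u(x_1),\,u'(x_1x_2),\,1-tx_2^p\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $m\equiv1\pmod p$, the Steinberg relation gives
\[
(u(x),\pi)=0,\qquad(u'(x),\pi t)=0,\qquad(1-tx^p,t)=0
\]
for all $x\in R$.
(For $x=0$ these are trivial.)

Suppose that $(z,\pi)=0$ and $z\in1+\pi^{j+1}oR$. Put
\[
c=1-z(1-\pi^jo)=\pi^joz+(1-z)\in\pi^jo\,(1+\pi R).
\]
Then $(z(1-\pi^jo),c)=0$ by the Steinberg relation, and $c/o$ is a reduced norm by Proposition~\ref{norms} and Theorem~\ref{global}.
So $\Near_j(z)$ holds.

Statement 1 follows, because $u(x_1)\in1+\pi^{p+1}oR$.

In statement 2 we have $x_1+x_2-x_3\in\pi R$ and $p\in\pi^2R$, so $x_1^p+x_2^p-x_3^p\in\pi^2R$.
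Since $2m\ge m+2$, we get
\[
u(x_1)u(x_2)-u(x_3)=-\pi^mo^p\,(x_1^p+x_2^p-x_3^p)+\pi^{2m}(o^2x_1x_2)^p\in\pi^{m+2}oR .
\]
As $u(x_3)$ is a unit of $R$, the element $u(x_1)u(x_2)/u(x_3)$ lies in $1+\pi^{m+2}oR$, as required.

For statement 3, only the last condition of $\Link$ remains.
Put $X=\pi^m(ox_1)^p$ and $Y=tx_2^p$, so that $z=1-X$, $z'=1-XY$ and $y=1-Y$.
If $X=0$, then $z/z'=1$ and there is nothing to prove.
Otherwise
\[
1-\frac z{z'}=\frac{Xy}{z'},
\]
which equals $\pi y/z'$ up to a $p$-th power, and the Steinberg relation applies.
\end{proof}

\begin{defi}
An element $z\in\Omega^*$ is a \emph{code} if there is an element $\val z\in k$ with
\[
Dz=\bigl(-(\bar o\val z)^p\eps^m,\ 0\bigr).
\]
We call $\val z$ its \emph{value}.
\end{defi}

The codes form a group, and $\val{z_1z_2}=\val{z_1}+\val{z_2}$.
A direct computation shows that $u(x)$ is a code with value $\bar x$.

\begin{lemma}\label{decode}
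The following hold in $\Omega$.
\begin{enumerate}
\item If $\Near_p(z)$ is satisfied, then $z$ is a code.
\item If $\Near_{m+1}(z)$ is satisfied, then $z$ is a code with value $0$.
\item Let $z_1,z_2,w$ be codes. Suppose that there are $z_2',w',y\in\Omega^*$ satisfying
\begin{equation}\label{product}
\begin{gathered}
\Link(z_2,z_2',1-t),\qquad\Link(w,w',1-t),\\
\Link(u(1),z_2',y),\qquad\Link(z_1,w',y).
\end{gathered}
\end{equation}
Then $\val w=\val{z_1}\val{z_2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use Proposition~\ref{Jzero} throughout.
Suppose that $\Near_j(z)$ holds and put $\delta=1-\pi^jo$.
Then $D_2z=0$, and both components of $D\delta$ lie in $\eps^jA$.
So $J(z\delta,c)=0$ gives
\[
D_1z\cdot D_2c\in\eps^jA .
\]
By Lemma~\ref{localnorm}, $D_2c$ is a unit, hence $D_1z\in\eps^jA$.
For $j=p$, Lemma~\ref{level} shows that $z$ is a code.
For $j=m+1$ we get $Dz=0$.
This proves statements 1 and 2.

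Next suppose that $z$ is a code with $Dz=(\alpha,0)$ and that $\Link(z,z',y)$ holds.
The first two conditions give $Dz'=(\beta,\beta)$ and $Dy=(0,\lambda)$ for some $\beta,\lambda\in A$.
Then $D(z/z')=(\alpha-\beta,-\beta)$ and $D(\pi y/z')=(1-\beta,\lambda-\beta)$, so the third condition gives
\begin{equation}\label{linkeq}
0=(\alpha-\beta)(\lambda-\beta)+\beta(1-\beta)=\alpha\lambda+\beta(1-\lambda-\alpha).
\end{equation}
For $y=1-t$ we have $\lambda=-t/(1-t)$, and $1-\lambda-\alpha$ is a unit.
Since $\alpha^2=0$, equation \eqref{linkeq} then gives $\beta=t\alpha$.

For a code $z$, write $D_1z=a(z)\eps^m$, so that $a(z)=-(\bar o\val z)^p$.
By the case just treated, the first line of \eqref{product} gives
\[
D_1z_2'=t\,a(z_2)\eps^m,\qquad D_1w'=t\,a(w)\eps^m .
\]
Let $\lambda_0\in k$ be the constant term of $D_2y$.
Applying \eqref{linkeq} to the second line of \eqref{product}, we find
\[
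a(u(1))\,\lambda_0+t\,a(z_2)\,(1-\lambda_0)=0,\qquad
a(z_1)\,\lambda_0+t\,a(w)\,(1-\lambda_0)=0 .
\]
The vector $(\lambda_0,1-\lambda_0)$ is nonzero, so the determinant vanishes:
\[
a(u(1))\,a(w)=a(z_1)\,a(z_2).
\]
As $\val{u(1)}=1$, this says $\val w^p=(\val{z_1}\val{z_2})^p$, which proves statement 3.
\end{proof}

\begin{theorem}\label{reduction}
There are a finite group $\Gamma$, a homomorphism $\rho\colon\mathcal G_{\Q(t)}\to\Gamma$, and an algorithm which computes from a system $S$ of polynomial equations over $\F_p[t]$ a surjection of finite groups $f_S\colon G_S\to\Gamma$, with the following property.
For every field $F$ with $\Q(t)\subseteq F\subseteq\Omega$, the lifting problem $(\rho,f_S)$ is solvable over $F$ if and only if $S$ has a solution in $\F_q(t)$.
\end{theorem}

\begin{proof}
Let $S'$ be the basic system of Proposition~\ref{basic}, with unknowns $X_1,\dots,X_n$.
We build a symbol system $S''$ over $E(t)$ as follows.
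\begin{itemize}
\item Let $z_1,z_2,z_3$ be the parameters $u(1),u(h),u(o)$. For $i>3$, take an unknown $z_i$ and impose $\Near_p(z_i)$.
\item For an equation $X_i+X_j=X_l$, impose $\Near_{m+1}(z_iz_j/z_l)$.
\item For an equation $X_iX_j=X_l$, take new unknowns $w,w',z',y$ and impose
\begin{gather*}
\Near_p(w),\qquad\Near_{m+1}(w/z_l),\\
\Link(z_j,z',1-t),\quad\Link(w,w',1-t),\quad\Link(u(1),z',y),\quad\Link(z_i,w',y).
\end{gather*}
\end{itemize}

Suppose that $S$ has a solution in $k$.
Then $S'$ has a solution in $H$.
Lift it to $x_1,\dots,x_n\in R$ with $x_1=1$, $x_2=h$ and $x_3=o$.
Put $z_i=u(x_i)$, and for each equation $X_iX_j=X_l$ put
\[
w=u(x_ix_j),\qquad w'=u'(x_ix_j),\qquad z'=u'(x_j),\qquad y=1-tx_j^p .
\]
Lemma~\ref{exact} shows that this extends to a solution of $S''$ in $E(t)$.
Here the condition on $w/z_l$ is statement 2 of the lemma for the triple $(x_ix_j,0,x_l)$.
The four links are statement 3 for the pairs $(x_j,1)$, $(x_ix_j,1)$, $(1,x_j)$ and $(x_i,x_j)$.

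Conversely, suppose that $S''$ has a solution in $\Omega$.
By Lemma~\ref{decode}, all $z_i$ are codes and their values satisfy $S'$.
So $S$ has a solution in $k$.

Apply Proposition~\ref{translate} to $S''$, and then Lemma~\ref{scalars} to the extension $E(t)/\Q(t)$.
This gives a lifting problem $(\rho,f_S)$ over $\Q(t)$.
The homomorphism $\rho$ depends only on the parameters, and $f_S$ is computable from $S$.
If $S$ has a solution in $k$, then $S''$ has a solution in $E(t)$, so $(\rho,f_S)$ is solvable over $\Q(t)$ and hence over $F$.
If $(\rho,f_S)$ is solvable over $F$, then it is solvable over $\Omega$.
The inclusion $E\subseteq K$ makes $\Omega$ a factor of $E(t)\otimes_{\Q(t)}\Omega$.
Therefore $S''$ has a solution in $\Omega$, and $S$ has a solution in $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We first embed $F$ in a field $\Omega$ as above.
Write $F=K_0(s,y)$, where $s$ is transcendental and $y$ is a root of an irreducible polynomial $\psi(s,Y)\in K_0[s][Y]$ which is monic in $Y$.
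Choose $a\in\Z$ such that $\psi(a,Y)$ is separable.
Let $K\supseteq K_0$ be a $p$-adic field as in Section~\ref{sec-symbol} in which $\psi(a,Y)$ has a root.
For large $N$, Hensel's Lemma gives a root of $\psi(a+p^Nt,Y)$ in $\Omega$.
So $F$ embeds in $\Omega$, with $(s-a)/p^N$ mapping to $t$.
If $F=K_0(s)$, we may simply take $t=s$.

By Theorems~\ref{reduction} and~\ref{pv}, no algorithm decides whether $(\rho,f_S)$ is solvable over $F$.
Let $P$ be the fixed field of the kernel of $\rho$ on $\mathcal G_F$, so that $\Gal(P/F)$ is a fixed subgroup of $\Gamma$.
An algorithm for embedding problems over $P/F$ would decide this question: apply it to each of the finitely many subgroups of $G_S$ with image $\Gal(P/F)$.
Hence there is no such algorithm.

For $F=\Q(t)$, take $p=2$, $K=\Q_2(\zeta_8)$, $E_0=\Q(\zeta_8)$ and $d=-7$.
The ramification index of $K$ is $4=p+2$, and $E/\Q$ is Galois of degree $8$.
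So the image of $\rho$ in $\Gamma=C^r\wr S_8$ is a $2$-group.
The kernel of $f_S$ is a $2$-group by Proposition~\ref{translate}.
Hence all the subgroups used above are $2$-groups.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{h10}]
We use the standard passage from lifting problems to homogeneous spaces (see for example \cite{PS}).
Let $t\in F$ be as in the previous proof, and let $\mathcal P$ be the $\Gamma$-torsor of $\rho$ over $\Q(t)$.
Embed $G_S$ in some $\SL_n$ over $\Q$ and let $N_S$ be the kernel of $f_S$.
The group $\Gamma=G_S/N_S$ acts on the right on $\SL_n/N_S$.
Let $X_S$ be the twist of $\SL_n/N_S$ by $\mathcal P$.
It is a homogeneous space of $\SL_n$ with geometric stabilizer $N_S$.
Being a quotient of an affine variety by a finite group, it has equations which can be computed from $S$.

An $F$-point of $X_S$ is a $\Gamma$-equivariant morphism $\mathcal P_F\to\SL_n/N_S$.
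Pulling back $\SL_n\to\SL_n/N_S$ along such a morphism gives a $G_S$-torsor which induces $\mathcal P_F$.
Conversely, since $H^1(F,\SL_n)$ is trivial, every $G_S$-torsor over $F$ has an equivariant morphism to $\SL_n$.
If the torsor induces $\mathcal P_F$, dividing by $N_S$ gives an $F$-point of $X_S$.
So $X_S(F)\ne\emptyset$ if and only if $(\rho,f_S)$ is solvable over $F$, and the result follows from Theorems~\ref{reduction} and~\ref{pv}.
\end{proof}

\end{document}
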